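# Vu's codegree conjecture and the asymptotic form of Reed's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Vu's 2002 conjecture: a graph of maximum degree at most $\Delta$ in which any two vertices have at most $\zeta\Delta$ common neighbours has list chromatic number at most $(\zeta+o(1))\Delta$. The result holds for correspondence colouring, and it suffices to bound the common neighbourhoods of $s$ vertices for any fixed $s$. The proof develops the capped weight process that Allen, Dhawan and Noel used for fractional colouring. A second argument with capped weights shows that every graph of large maximum degree $\Delta$ satisfies $\chi\le(\Delta+\omega)/2+\Delta^{3/4}\ln\Delta$. This proves Reed's conjecture asymptotically.

## 1. Introduction

Graphs are finite and simple. For $s\ge2$, let $\Delta_s(G)$ be the largest number of common neighbours of $s$ distinct vertices of $G$.

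### 1.1 Vu's conjecture

**Conjecture (Vu [20]).** For all $\zeta,\varepsilon>0$ and sufficiently large $\Delta$, every graph with $\Delta(G)\le\Delta$ and $\Delta_2(G)\le\zeta\Delta$ has list chromatic number $\chi_\ell(G)\le(\zeta+\varepsilon)\Delta$.

Cliques show that the constant $\zeta$ is best possible. The conjecture implies Kahn's theorem [13] on the list chromatic index of linear hypergraphs. To our knowledge, the best previous results are these.

- Hurley, de Joannis de Verclos and Kang [12] proved the bound for the ordinary chromatic number when $\zeta>1-o(\varepsilon^{2/3})$.
- Bradshaw, Dhawan, Methuku and Wigal [5] proved $\chi(G)\le(\zeta^{1/32}+o(1))\Delta$ for small $\zeta$. If only $\Delta_s(G)\le\zeta\Delta$ is assumed, their exponent is $1/(16s)$.
- Kelly, Kühn and Osthus [14] proved a special case concerning nearly disjoint unions of bounded-degree graphs.
- Cook, Kang, Robinson and Zwaneveld [6] proved $\chi(G)\le\Delta_2(G)+3$ for claw-free graphs.

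Even the consequence $\alpha(G)\ge|V(G)|/((\zeta+\varepsilon)\Delta)$ was open [5, 14].

An *independent transversal* of a vertex-partitioned graph is an independent set with exactly one vertex in each part.

**Theorem 1.** For every integer $s\ge2$ and all $\zeta,\varepsilon>0$, the following holds for sufficiently large $\Delta$. Let $H$ be a graph with $\Delta(H)\le\Delta$ and $\Delta_s(H)\le\zeta\Delta$. Suppose that $V(H)$ is partitioned into independent sets of size at least $(\zeta+\varepsilon)\Delta$, and that each vertex has at most one neighbour in each part. Then $H$ has an independent transversal.

A *cover* $H$ of $G$ replaces each vertex by a part and each edge by a matching between the corresponding parts. The correspondence chromatic number $\chi_{DP}(G)$ is the least $k$ such that every cover with parts of size $k$ has an independent transversal. List colouring is the case where the matchings join equal colours.

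Every cover satisfies $\Delta(H)\le\Delta(G)$ and $\Delta_s(H)\le\Delta_s(G)$, since two vertices in the same part have no common neighbour. Applying Theorem 1 with error $\varepsilon/3$, and with $\zeta$ ranging over finitely many multiples of $\varepsilon/3$, gives the following.

**Corollary 2.** For every $s\ge2$, $\varepsilon>0$ and sufficiently large $\Delta$, every graph of maximum degree at most $\Delta$ satisfies
$$\chi_\ell(G)\le\chi_{DP}(G)\le\Delta_s(G)+\varepsilon\Delta .$$
In particular, Vu's conjecture is true.

### 1.2 Reed's conjecture

Reed [19] conjectured that $\chi\le\lceil(\Delta+1+\omega)/2\rceil$, where $\omega$ is the clique number. He proved $\chi\le\lceil(1-a)(\Delta+1)+a\omega\rceil$ for some $a>0$. For large $\Delta$, the constant was raised to $1/26$ [3], to $1/13$ [7], and to $0.119$ [12], the best value we know of. The conjectured value $1/2$ is known for the fractional chromatic number [16, Chapter 21].

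**Theorem 3.** Every graph $G$ of sufficiently large maximum degree $\Delta$ satisfies
$$\chi(G)\le\frac{\Delta+\omega(G)}2+\Delta^{3/4}\ln\Delta .$$

We do not prove the exact form of Reed's conjecture.

### 1.3 Method and credit

Allen, Dhawan and Noel [1] sample an independent set by dividing the weight of each surviving vertex by its probability of survival. This preserves every expected weight. They cap the weights, and use a second moment to show that the cap costs almost nothing. Their process comes from [8], and capped weights go back to Johansson (see [16, Chapter 13]).

We follow this scheme, using unconditional survival probabilities and a bounded number of parallel rounds. The second moment in [1] relies on $C_4$-freeness, whereas linear codegrees create strong correlations. We therefore split each neighbourhood into a near part, a far part and a negligible remainder. The second moment controls the far part. Weak regularity [10] and the codegree hypothesis show that the near part costs only a constant factor, and **this constant does not depend on the cap**. Splitting at a negligible scale is a familiar device, used recently for the Alon–Kim conjecture in [18].

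The proof of Theorem 3 is logically independent. It puts capped reciprocal weights on exchanges in a random optimal partial colouring. It also draws on the fractional argument in [16], the solo neighbours of Kierstead and Kostochka [15], the switching method, and Bernshteyn's use of the local lemma [2].

### 1.4 Tools

We use three published results.

**Local lemma** [9]. Let $(\mathcal B_i)$ be finitely many events. Suppose that each index $i$ belongs to a set $D_i$ of at most $D$ indices such that $\Pr[\mathcal B_i\mid\bigcap_{j\in S}\overline{\mathcal B_j}]\le p$ whenever $S\cap D_i=\emptyset$ and the condition has positive probability. If $4pD\le1$, then with positive probability no $\mathcal B_i$ occurs.

**Haxell's theorem** [11]. A graph of maximum degree at most $d$, partitioned into nonempty parts of size at least $2d$, has an independent transversal.

**Moment inequality** [4, Theorem 2]. Let $Z$ be a bounded function of finitely many independent variables $\xi=(\xi_y)$. Let $Z^{(y)}$ be its value after $\xi_y$ is resampled, and put $\mathcal V=\sum_y\mathbb E[(Z-Z^{(y)})^2\mid\xi]$. For each integer $k\ge1$,
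$$\mathbb E(Z-\mathbb EZ)^{2k}\le C_k\,\mathbb E\,\mathcal V^k,$$
where $C_k$ depends only on $k$.

## 2. The weight process

Sections 2–4 prove Theorem 1. We may assume that $\zeta,\varepsilon\le1$ and that every part has exactly $q=\lceil(\zeta+\varepsilon)\Delta\rceil\le3\Delta$ vertices.

Write $N(x)$ for the neighbourhood of $x$ in $H$, and $P(x)$ for the part containing $x$. Put $N^+(x)=N(x)\cup P(x)$. Then $x\in N^+(x)$, $|N^+(x)|\le4\Delta$, and the relation $y\in N^+(x)$ is symmetric.

Define
$$\lambda=\frac1{\zeta+\varepsilon},\qquad \eta=1-\lambda\zeta>0,\qquad c=\frac\eta8e^{-4s\lambda/\eta},\qquad K_0=\frac1c+2,\qquad K=3e^{2\lambda K_0}.$$
Note that $1/q\le\lambda/\Delta$. Next fix an integer $T\ge2\lambda K_0$ so large that
$$\theta:=\frac{4\lambda K(1+\ln T)}{T}\le\frac1{4\lambda K},\tag{1}$$
and put $\kappa=\lambda KT$. Throughout, $\Delta$ is large compared with all constants.

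Start with $J_0=\emptyset$. For $t=0,\dots,T-1$, call $x$ *eligible* in round $t$ if $J_t\cap N^+(x)=\emptyset$. Define the deterministic numbers
$$b_t(x)=\Pr[J_t\cap N^+(x)=\emptyset],\qquad w_t(x)=\min\Big\{\frac1{b_t(x)},\frac{KT}{T-t}\Big\},$$
with $1/0=\infty$. Put each vertex $x$ into a set $X_t$ with probability
$$\frac{w_t(x)}{Tq}\le\frac{\lambda K}{(T-t)\Delta},\tag{2}$$
independently of all other choices. Obtain $J_{t+1}$ from $J_t$ by adding the eligible vertices of $X_t$. Finally, let
$$I=\{x:\ J_T\cap N^+(x)=\{x\}\}.$$
The set $I$ is independent and meets each part at most once.

The process is a function of the independent variables $\xi_x=\{t:x\in X_t\}$. Call $x$ *marked* if $\xi_x\ne\emptyset$. By (2), this has probability at most $\kappa/\Delta$. In round $t$, the vertex $x$ is added with probability $b_t(x)w_t(x)/(Tq)\le1/(Tq)$. Hence, for every vertex $x$, vertex set $F$ and $t\le T$,
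$$\Pr[x\in J_t]\le\frac t{Tq}\le\frac\lambda\Delta,\qquad \Pr[F\subseteq J_t]\le\Big(\frac\kappa\Delta\Big)^{|F|}.\tag{3}$$

### Locality and covariances

For a vertex set $W$, put $Q_0=W$, and obtain $Q_{j+1}$ from $Q_j$ by adding $N^+(x)$ for every marked $x\in Q_j$. Write $Q(W)=Q(W;\xi)=Q_{T+1}$.

Equivalently, $y\in Q(W)$ if and only if there is a *marked path* from $W$ to $y$. This is a sequence of distinct vertices $x_0,\dots,x_j=y$ with $0\le j\le T+1$, $x_0\in W$, $x_{i+1}\in N^+(x_i)$, and $x_0,\dots,x_{j-1}$ marked.

Let $A$ be the symmetric $0/1$ matrix of the relation $y\in N^+(x)$, and set
$$M=\sum_{j=0}^{T+1}\Big(\frac{\kappa A}\Delta\Big)^j,\qquad \Gamma=2\kappa M^2,\qquad C=2\kappa\Big(\sum_{j=0}^{T+1}(5\kappa)^j\Big)^2.$$
The matrix $\Gamma$ is symmetric and nonnegative, with row sums at most $C$.

**Lemma 4.**

(a) If $\xi'$ agrees with $\xi$ on $Q(W;\xi)$, then $Q(W)$, $I\cap W$ and all the sets $J_t\cap W$ are the same for $\xi'$ as for $\xi$.

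(b) The event $y\in Q(W)$ does not depend on $\xi_y$. Its probability is at most $(M\mathbf 1_W)(y)$.

*Proof.* Induction on $j$ shows that the sets $Q_j$ agree. Induction on $t$ then shows that the sets $J_t\cap Q_{T+1-t}$ agree. Indeed, an unmarked vertex is never added, while a marked $x\in Q_{T-t}$ has $N^+(x)\subseteq Q_{T+1-t}$. Also, $J_T\cap Q_1$ determines $I\cap W$. This proves (a). Part (b) follows from the description by marked paths and a union bound. ∎

For a fixed $t\le T$, let $Y(W)$ be the indicator of the event $J_t\cap W=\emptyset$.

**Lemma 5.** For all vertex sets $W,W'$ and every vertex $x$,
$$|\operatorname{Cov}(Y(W),Y(W'))|\le\frac1\Delta\langle\mathbf 1_W,\Gamma\mathbf 1_{W'}\rangle,\tag{4}$$
$$|\operatorname{Cov}(Y(N(x)),Y(P(x)))|\le\frac C\Delta.\tag{5}$$

*Proof.* We use a standard decision-tree coupling (compare [17]). Let $\xi'$ be an independent copy of $\xi$. Let $\xi''$ equal $\xi$ on $Q(W;\xi)$ and $\xi'$ elsewhere. By Lemma 4(a), $\xi''=z$ exactly when $\xi$ agrees with $z$ on $Q(W;z)$ and $\xi'$ agrees with $z$ elsewhere. So $\xi''$ has the same distribution as $\xi$.

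Write $f=Y(W)$ and $g=Y(W')$. Since $f(\xi'')=f(\xi)$,
$$\operatorname{Cov}(f,g)=\mathbb E\big[f(\xi)\,(g(\xi'')-g(\xi'))\big].$$
If $g(\xi'')\ne g(\xi')$, then some $y$ satisfies
$$y\in Q(W;\xi),\qquad y\in Q(W';\xi'),\qquad \xi_y\ne\xi'_y.$$
By Lemma 4(b), these three events are independent. The last has probability at most $2\kappa/\Delta$. Summing over $y$ gives (4).

For (5), let $P=P(x)$ and $\phi=\mathbf 1_P+\mathbf 1/\Delta$. The vector $A\mathbf 1_P$ equals $q$ on $P$ and is at most $1$ elsewhere. Thus $A\phi\le5\Delta\phi$ pointwise, and so $\Gamma\mathbf 1_P\le\Gamma\phi\le C\phi$. Since $N(x)\cap P=\emptyset$, we get $\langle\mathbf 1_{N(x)},\Gamma\mathbf 1_P\rangle\le C$. Now apply (4). ∎

## 3. The cap has no effect

The next lemma is the only place where the codegree hypothesis is used. The constant $c$ depends on neither $R$ nor the cap.

**Lemma 6.** For every $R\ge1$ there is $n_0$, independent of $H$ and $\Delta$, with the following property. If $t\le T$ and $|B|\le R\Delta$, then all but at most $n_0$ vertices $u$ satisfy
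$$\Pr[J_t\cap B\cap N(u)=\emptyset]\ge c .$$

*Proof.* Put $\rho=c/(\kappa Re^{\kappa R})$ and $n_0=s^2\lambda\,2^{1/\rho^2}/\eta$. Let $S$ be the set of vertices that violate the inequality, and suppose $|S|>n_0$. In particular $B\neq\emptyset$. Choose $u\in S$ uniformly, independently of $J=J_t$. For $y\in B$, let $Z_y$ be the indicator of $uy\in E(H)$, viewed as a function on $S$.

*Step 1: a partition of $S$.* For a partition $\mathcal P$ of $S$, put $f_y=\mathbb E_u[Z_y\mid\mathcal P]$. We claim that some $\mathcal P$ with at most $2^{1/\rho^2}$ cells satisfies
$$\sum_{y\in B}\big|\mathbb E_u[(Z_y-f_y)g]\big|\le\rho|B|\qquad\text{for all }g:S\to[0,1].\tag{6}$$

Start with the trivial partition. If (6) fails, then by convexity it fails for the indicator $g$ of some set. Refine $\mathcal P$ by this set, and let $f'_y$ be the new conditional expectations. Then $\mathbb E_u[(Z_y-f_y)g]=\mathbb E_u[(f'_y-f_y)g]$. By orthogonality and Cauchy–Schwarz,
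$$\frac1{|B|}\sum_y\mathbb E_u\big[(f'_y)^2-f_y^2\big]=\frac1{|B|}\sum_y\mathbb E_u(f'_y-f_y)^2>\rho^2 .$$
The quantity $|B|^{-1}\sum_y\mathbb E_uf_y^2$ lies in $[0,1]$, so there are at most $1/\rho^2$ refinements. This proves the claim.

*Step 2: replacing adjacencies by densities.* For $y_1,\dots,y_k\in B$, put
$$D(y_1,\dots,y_k)=\mathbb E_u\Big[\prod_i(1-Z_{y_i})-\prod_i(1-f_{y_i})\Big].$$
The difference of products telescopes as $\sum_i(f_{y_i}-Z_{y_i})g_i$, where $g_i$ takes values in $[0,1]$ and does not depend on $y_i$. By (6), the sum of $|D|$ over $B^k$ is at most $k\rho|B|^k$. The function $D$ is symmetric, so we may also evaluate it on sets. By (3),
$$\mathbb E_J|D(J\cap B)|\le\sum_{k\ge1}\Big(\frac\kappa\Delta\Big)^k\frac{k\rho|B|^k}{k!}\le\rho\kappa Re^{\kappa R}=c.\tag{7}$$

*Step 3: using the codegrees.* Choose $u_1,\dots,u_s$ independently and uniformly from the cell containing $u$. Their expected number of common neighbours in $B$ is $\mathbb E_u\sum_yf_y^s$. The probability that two of them coincide is at most $\binom s2|\mathcal P|/|S|\le\eta/(2\lambda)$. Hence
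$$\mathbb E_u\sum_yf_y^s\le\Big(\zeta+\frac\eta{2\lambda}\Big)\Delta .$$
We also have $\mathbb E_u\sum_yf_y\le\Delta$. Put $\Sigma_i=\sum_{y\in J\cap B}f_y^i$. By (3),
$$\mathbb E\Sigma_s\le1-\eta/2,\qquad \mathbb E\Sigma_1\le\lambda .$$

For $f\in[0,1]$ we have
$$1-f=\frac{1-f^s}{1+f+\dots+f^{s-1}}\ge(1-f^s)e^{-sf}.$$
Therefore
$$\prod_{y\in J\cap B}(1-f_y)\ge\max\{1-\Sigma_s,0\}\,e^{-s\Sigma_1}\ge e^{-4s\lambda/\eta}\big(1-\Sigma_s-\mathbf 1[\Sigma_1>4\lambda/\eta]\big).$$
By Markov's inequality, the right side has expectation at least $e^{-4s\lambda/\eta}(\eta/2-\eta/4)=2c$. With (7), this gives
$$\mathbb E_u\Pr_J[J\cap B\cap N(u)=\emptyset]\ge c,$$
contradicting the definition of $S$. ∎

We now bound the total weight of the eligible vertices in a neighbourhood.

**Lemma 7.** Fix $\delta>0$. If $\Delta$ is large, then for every $t<T$ and every vertex $v$,
$$\Pr\Big[\frac1\Delta\sum_{u\in N(v)}w_t(u)\,Y(N^+(u))>K_0\Big]\le\delta .$$

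*Proof.* All sums over $u$ range over $N(v)$. Recall that $w_t(u)\le KT$. Fix $\beta\in(0,1)$ with
$$KT(\lambda+2C)\beta\le c/2,\qquad 8C(KT)^2\beta\le\delta .$$

Put $h(y)=|N(y)\cap N(v)|/\Delta$, so that $\sum_yh(y)\le\Delta$. The $\lceil1/\beta\rceil$ intervals $[\beta^{i+1},\beta^i)$ with $0\le i<1/\beta$ are disjoint. So for one of these values $\tau=\beta^i$, the set
$$B'=\{y:\beta\tau\le h(y)<\tau\}$$
satisfies $\sum_{y\in B'}h(y)\le\beta\Delta$. Let $B=\{y:h(y)\ge\tau\}$. Then $|B|\le\Delta/\tau\le R\Delta$, where $R=\beta^{-1/\beta}$.

For $u\in N(v)$, let $F_u=P(u)\cup\big(N(u)\setminus(B\cup B')\big)$, and put
$$Y_u^{\rm near}=Y(N(u)\cap B),\qquad Y_u^{\rm mid}=Y(N(u)\cap B'),\qquad Y_u^{\rm far}=Y(F_u).$$
The product of these three indicators is $Y(N^+(u))$. So the random variable in the lemma is at most
$$Z=\frac1\Delta\sum_uw_t(u)Y_u^{\rm far}.$$

Let $g=\Delta^{-1}\sum_u\mathbf 1_{F_u}$. The parts $P(u)$ are distinct, so $g\le\beta\tau+1/\Delta\le2\beta\tau$ pointwise. Also $\sum_yg(y)\le4\Delta$. From (3) and (4) we obtain
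$$\frac1\Delta\sum_u\mathbb E(1-Y_u^{\rm mid})\le\frac\lambda\Delta\sum_{y\in B'}h(y)\le\lambda\beta,\tag{8}$$
$$\frac1\Delta\sum_u|\operatorname{Cov}(Y_u^{\rm far},Y_u^{\rm near})|\le\frac{\langle g,\Gamma\mathbf 1_B\rangle}\Delta\le\frac{2\beta\tau C|B|}\Delta\le2C\beta,\tag{9}$$
$$\operatorname{Var}Z\le\frac{(KT)^2}\Delta\langle g,\Gamma g\rangle\le8C(KT)^2\beta\le\delta.\tag{10}$$

By Lemma 6, all but $n_0$ vertices $u$ have $\mathbb EY_u^{\rm near}\ge c$. For these vertices,
$$b_t(u)\ge c\,\mathbb EY_u^{\rm far}-|\operatorname{Cov}(Y_u^{\rm far},Y_u^{\rm near})|-\mathbb E(1-Y_u^{\rm mid}).$$
Multiply by $w_t(u)/(c\Delta)$ and sum. Using $w_t(u)b_t(u)\le1$, (8) and (9), we get
$$\mathbb EZ\le\frac1c+\frac{KT(\lambda+2C)\beta}c+\frac{KTn_0}\Delta\le\frac1c+1=K_0-1 .$$
Chebyshev's inequality and (10) finish the proof. ∎

**Proposition 8.** For every vertex $x$ and every part $P$,
$$\Pr[I\cap N(x)=\emptyset]\ge2/K,\qquad \Pr[I\cap P=\emptyset]\le\theta .$$

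*Proof.* Let $a_t(x)=\Pr[J_t\cap N(x)=\emptyset]$, and apply Lemma 7 with $v=x$ and $\delta=1/(KT)$. Condition on $J_t$. Outside the exceptional event of that lemma, a neighbour of $x$ is added in round $t$ with probability at most $K_0\Delta/(Tq)\le\lambda K_0/T\le1/2$. Thus
$$a_{t+1}(x)\ge(1-\lambda K_0/T)\,a_t(x)-\delta .$$
Since $a_0(x)=1$, it follows that for all $t\le T$,
$$a_t(x)\ge e^{-2\lambda K_0}-T\delta=2/K .$$
As $I\subseteq J_T$, this proves the first assertion.

By (3), $J_t$ misses $P(x)$ with probability at least $1-t/T$. So (5) gives, for $t<T$,
$$b_t(x)\ge\frac{2(T-t)}{KT}-\frac C\Delta\ge\frac{T-t}{KT}.$$
Hence $w_t(x)=1/b_t(x)$, and $x$ is added in round $t$ with probability exactly $1/(Tq)$.

If $x$ is added in round $t$ and no other vertex of $N^+(x)$ lies in $X_t$, then $x\in I$. These two events are independent, and $x$ is added at most once. By (2),
$$\Pr[x\in I]\ge\sum_{t=0}^{T-1}\frac1{Tq}\Big(1-\frac{4\lambda K}{T-t}\Big)\ge\frac{1-\theta}q .$$
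The $q$ events $x\in I$ with $x\in P$ are disjoint, which proves the second assertion. ∎

## 4. Completing the transversal

**Lemma 9.** Let $W_1,\dots,W_n$ be disjoint vertex sets with $n\le3\Delta$ and $|W_i|\le3\Delta$. Let $Z$ count the indices $i$ with $I\cap W_i=\emptyset$. For every fixed $r$, if $\Delta$ is large, then
$$\Pr\big[|Z-\mathbb EZ|>\Delta^{3/4}\big]\le\Delta^{-r}.$$

*Proof.* Let $\nu(y)$ count the indices $i$ with $y\in Q(W_i)$. By Lemma 4(a), resampling $\xi_y$ changes $Z$ by at most $\nu(y)$. It changes nothing unless $y$ is marked before or after resampling. Thus, in the notation of the moment inequality,
$$\mathcal V\le\sum_y\nu(y)^2\big(\mathbf 1[y\text{ marked}]+\kappa/\Delta\big).$$

Let $\mathcal R$ be the set of vertices reachable from $\bigcup_iW_i$ in at most $T+1$ steps of the relation $N^+$. Then $|\mathcal R|\le\Delta^{O(1)}$, and $\nu$ vanishes outside $\mathcal R$. In particular, $\mathcal V\le\Delta^{O(1)}$ always.

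Put $\ell=\lceil\ln^2\Delta\rceil$. Let $\mathcal G$ be the event that every $W_i$, and every $N^+(y)$ with $y\in\mathcal R$, contains at most $\ell$ marked vertices. It fails with probability at most $\Delta^{O(1)}(4\kappa)^\ell/\ell!$, which is smaller than any fixed power of $1/\Delta$.

Suppose $\mathcal G$ holds, and put $\Lambda=\sum_{j=0}^{T+1}\ell^j$. Tracing marked paths backwards from $y$, and using that the $W_i$ are disjoint, gives $\nu(y)\le\Lambda$. Tracing them forwards shows that $Q(W_i)$ has at most $\ell\Lambda$ marked vertices, and hence at most $4\Delta(1+\ell\Lambda)$ vertices in all. Consequently
$$\mathcal V\le\Lambda\sum_i\sum_{y\in Q(W_i)}\big(\mathbf 1[y\text{ marked}]+\kappa/\Delta\big)\le\Delta(\ln\Delta)^{O(1)} .$$

So $\mathbb E\,\mathcal V^k\le\Delta^{k+o(1)}$ for each fixed $k$. The moment inequality and Markov's inequality bound the probability in the lemma by $\Delta^{-k/2+o(1)}$. Take $k>2r$. ∎

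**Proof of Theorem 1.** Consider two kinds of bad event.

- For a part $P$: fewer than $q/K$ of its vertices have no neighbour in $I$.
- For a vertex $x$: more than $2\theta\Delta$ of its neighbours lie in parts missed by $I$.

The sets $N(x)$ with $x\in P$ are disjoint, and so are the sets $P(u)$ with $u\in N(x)$. By Proposition 8 and Lemma 9, each bad event has probability at most $\Delta^{-2T-7}$.

Assign each event a centre: any vertex of $P$ for the first kind, and $x$ for the second. The event depends only on variables within $T+3$ steps of $N^+$ from its centre. It therefore shares variables with at most $2(4\Delta)^{2T+6}$ events. By the local lemma, some outcome avoids all bad events.

Fix such an outcome. In each part missed by $I$, keep the vertices with no neighbour in $I$. The kept vertices induce a graph of maximum degree at most $2\theta\Delta$. By (1), its parts have size at least
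$$q/K\ge\Delta/(\lambda K)\ge4\theta\Delta .$$
Haxell's theorem gives an independent transversal of these parts. Its union with $I$ is an independent transversal of $H$. ∎

## 5. Proof of Theorem 3

The notation in this section is independent of Sections 2–4. Let $\omega=\omega(G)$ and
$$m=\sqrt\Delta,\qquad \gamma=\Delta^{3/4}\ln\Delta,\qquad q=\lceil(\Delta+\omega+\gamma)/2\rceil .$$
Let $\Phi$ be the set of proper partial colourings of $G$ with colours $1,\dots,q$ that colour as many vertices as possible. Call uncoloured vertices *holes*. We will find $\varphi\in\Phi$ in which every vertex has few holes in its neighbourhood.

### Moves and weights

Let $\varphi\in\Phi$ and let $u$ be coloured. Let $W_\varphi(u)$ be the set of neighbours of $u$ whose only neighbour of colour $\varphi(u)$ is $u$. Let $U_\varphi(u)$ be the set of holes in $W_\varphi(u)$, and put $h_\varphi(u)=|U_\varphi(u)|$.

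A *move* of $\varphi$ is a pair $(v,u)$ with $v\in U_\varphi(u)$. Performing it gives $v$ the colour of $u$ and uncolours $u$, which produces another member of $\Phi$. The *weight* of the move is
$$\frac1{\max\{h_\varphi(u),m\}} .$$
For a vertex set $W$, the total weight of the moves $(v,u)$ with $v\in W$ is
$$F_W(\varphi)=\sum_{u\text{ coloured}}\frac{|U_\varphi(u)\cap W|}{\max\{h_\varphi(u),m\}}.\tag{11}$$

**Lemma 10.** Let $\varphi\in\Phi$.

(a) Each hole is the first entry of at least $\omega+\gamma$ moves.

(b) If the move $(v,u)$ turns $\varphi$ into $\psi$, then $(u,v)$ is a move of $\psi$ with the same weight.

(c) In the situation of (b), $|F_W(\psi)-F_W(\varphi)|\le6m$ for every fixed $W$.

*Proof.* (a) By maximality, every colour appears in the neighbourhood of every hole. At least $2q-\Delta\ge\omega+\gamma$ colours therefore appear there exactly once.

(b) Let $S$ be the colour class of $u$ in $\varphi$, with $u$ removed. Since every hole sees every colour, $U_\varphi(u)$ is exactly the set of holes of $\varphi$ with no neighbour in $S$. Likewise, $U_\psi(v)$ is the set of holes of $\psi$ with no neighbour in $S$. Hence $U_\psi(v)=(U_\varphi(u)\setminus\{v\})\cup\{u\}$.

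(c) Compare the sets of moves of $\varphi$ and $\psi$. At most $2\Delta$ of these moves have first entry $u$ or $v$. Any other hole whose moves change is adjacent to $u$ or $v$. It loses at most one move and gains at most one, because only one colour class changes. So the two sets differ in at most $6\Delta$ pairs.

Inserting or deleting one pair affects a single term $a/\max\{h,m\}$ of (11), where $0\le a\le h$, and changes it by at most $1/m$. The total change is at most $6\Delta/m=6m$. ∎

Call a coloured vertex $v$ *mobile* if $h_\varphi(v)\ge2$.

**Lemma 11.** Let $x$ be coloured in $\varphi\in\Phi$, and let $W=W_\varphi(x)$.

(a) Two mobile vertices of $W$ with different colours are adjacent.

(b) Every mobile vertex of $W$ is adjacent to every hole in $W$.

*Proof.* Suppose a nonadjacent pair violates (a) or (b). Uncolour $x$ and give its colour to both vertices of the pair. Then give the old colour of each mobile member $v$ of the pair to a hole in $U_\varphi(v)$.

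In case (a), mobility lets us choose two distinct holes. In case (b), the chosen hole is adjacent to $v$, so it is not the other member of the pair. The old colours are distinct from each other and from $\varphi(x)$, so the result is proper. Two holes have been coloured and one vertex has been uncoloured, contradicting maximality. ∎

### A switching estimate

**Lemma 12.** Let $\emptyset\ne\Phi'\subseteq\Phi$, $W\subseteq V(G)$ and $0<b\le2\Delta$. Suppose that some moves of the colourings in $\Phi'$ are declared *allowed*, so that:

1. every allowed move leads to a colouring in $\Phi'$;
2. the allowed moves of each $\varphi\in\Phi'$ have total weight at least $F_W(\varphi)-2m$;
3. the allowed moves leading to each $\psi\in\Phi'$ have total weight at most $b$.

Then the proportion of $\varphi\in\Phi'$ with $F_W(\varphi)\ge b+\gamma/2$ is at most $e^{-\Omega(\ln^2\Delta)}$, with an absolute implied constant.

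*Proof.* Let $n(t)$ count the $\varphi\in\Phi'$ with $F_W(\varphi)\ge t$. Sum the weights of the allowed moves of these colourings. By Lemma 10(c),
$$(t-2m)\,n(t)\le b\,n(t-6m).$$
For $t\ge b+\gamma/4$, we have $(t-2m)/b\ge1+\gamma/(10\Delta)$. Starting from $t=b+\gamma/2$, we can apply this $\lfloor\gamma/(24m)\rfloor$ times. The proportion is therefore at most
$$\Big(1+\frac\gamma{10\Delta}\Big)^{-\lfloor\gamma/(24m)\rfloor}=e^{-\Omega(\ln^2\Delta)}.\qquad∎$$

Choose $\varphi\in\Phi$ uniformly. For a vertex $x$, let $\mathcal B_x$ be the event that at least one of the following holds:

(i) $F_{N(x)}(\varphi)\ge2\Delta$;

(ii) $x$ is coloured and $F_{W_\varphi(x)}(\varphi)\ge\omega+\gamma$.

**Lemma 13.** Condition on any possible restriction of $\varphi$ to the vertices at distance more than $2$ from $x$. Then $\mathcal B_x$ has probability at most $e^{-\Omega(\ln^2\Delta)}$.

*Proof.* Let $\Phi_0\subseteq\Phi$ consist of the colourings with the given restriction. Moves with first entry in $N(x)$ preserve $\Phi_0$. By Lemma 10(b), the moves with first entry $v$ that lead to a given $\psi$ have total weight
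$$\frac{h_\psi(v)}{\max\{h_\psi(v),m\}}\le1\tag{12}$$
if $v$ is coloured in $\psi$. There are no such moves otherwise.

For (i), apply Lemma 12 to $\Phi_0$ with $W=N(x)$ and $b=\Delta$, allowing all moves with first entry in $W$.

For (ii), condition further on the colour of $x$ and on that entire colour class. Let $\Phi'$ be the resulting set of colourings. The set $W=W_\varphi(x)$ is the same for all $\varphi\in\Phi'$. Allow a move $(v,u)$ from $\varphi\in\Phi'$ to $\psi$ if

- $v\in W$ and $u\ne x$, and
- no vertex of $W\setminus\{v\}$ with colour $\psi(v)$ is mobile in $\psi$.

The first requirement forces $\varphi(u)\ne\varphi(x)$, so $\psi\in\Phi'$. This is condition 1 of Lemma 12.

To check condition 2, fix $\varphi$ and consider the excluded moves with $v\in W$. Those with $u=x$ have total weight at most $1$. Every other one has a witness $v'\in W\setminus\{v\}$ that is mobile in $\psi$ and satisfies $\varphi(v')=\psi(v')=\psi(v)$.

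The witness determines the move. It is not adjacent to $v$, but by Lemma 11(b), applied to $\psi$, it is adjacent to every other hole of $\varphi$ in $W$. This identifies $v$. Then $u$ is the unique neighbour of $v$ with colour $\varphi(v')$ in $\varphi$. So there are at most $|W|\le\Delta$ such moves, and the excluded weight is at most $1+\Delta/m\le2m$.

To check condition 3, fix $\psi$ and group the allowed moves leading to it by their first entry $v$. By (12), each non-mobile $v$ contributes at most $1/m$, for a total of at most $m$. A mobile $v$ contributes at most $1$, and it contributes only if it is the sole mobile vertex of its colour in $W$. By Lemma 11(a), such vertices form a clique. So condition 3 holds with $b=\omega+m$.

Since $b+\gamma/2\le\omega+\gamma$, Lemma 12 gives the required bound for (ii) within each $\Phi'$. Averaging over the choices of $\Phi'$ completes the proof. ∎

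### Conclusion

The event $\mathcal B_y$ is determined by the colouring within distance $4$ of $y$. If $y$ is at distance at least $7$ from $x$, then $\mathcal B_y$ is determined by the restriction in Lemma 13. The local lemma therefore applies with $D=\Delta^7$, and some $\varphi\in\Phi$ avoids every $\mathcal B_x$.

Choose a coloured vertex $x$ maximising $h_\varphi(x)$, and call the maximum $h$. By Lemma 10(a), the moves of each hole have total weight at least $(\omega+\gamma)/\max\{h,m\}$. If $h\ge m$, then the $h$ holes in $W_\varphi(x)$ give $F_{W_\varphi(x)}(\varphi)\ge\omega+\gamma$, so $\mathcal B_x$ occurs. Hence $h<m$.

The moves of each hole thus have total weight at least $\gamma/m$. Since $F_{N(y)}(\varphi)<2\Delta$ for every $y$, each vertex is adjacent to at most
$$\frac{2\Delta m}\gamma=\frac{2\Delta^{3/4}}{\ln\Delta}$$
holes. Colouring the holes greedily with new colours gives
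$$\chi(G)\le q+\frac{2\Delta^{3/4}}{\ln\Delta}+1\le\frac{\Delta+\omega}2+\Delta^{3/4}\ln\Delta .\qquad∎$$

## References

1. P. Allen, A. Dhawan, J. A. Noel, *Sharp bounds for the fractional chromatic number of high-girth $d$-degenerate graphs*, arXiv:2607.26271.
2. A. Bernshteyn, *The Johansson–Molloy theorem for DP-coloring*, Random Structures Algorithms 54 (2019).
3. M. Bonamy, T. Perrett, L. Postle, *Colouring graphs with sparse neighbourhoods: bounds and applications*, arXiv:1810.06704.
4. S. Boucheron, O. Bousquet, G. Lugosi, P. Massart, *Moment inequalities for functions of independent random variables*, Ann. Probab. 33 (2005).
5. P. Bradshaw, A. Dhawan, A. Methuku, M. C. Wigal, *Toward Vu's conjecture*, arXiv:2508.16818.
6. L. Cook, R. J. Kang, E. Robinson, G. Zwaneveld, *Vu's conjecture holds for claw-free graphs*, arXiv:2510.15553.
7. M. Delcourt, L. Postle, *On the list coloring version of Reed's conjecture*, Electron. Notes Discrete Math. 61 (2017).
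8. A. Dhawan, *Fractional coloring via entropy*, arXiv:2603.17730.
9. P. Erdős, J. Spencer, *Lopsided Lovász local lemma and Latin transversals*, Discrete Appl. Math. 30 (1991).
10. A. Frieze, R. Kannan, *Quick approximation to matrices and applications*, Combinatorica 19 (1999).
11. P. E. Haxell, *A note on vertex list colouring*, Combin. Probab. Comput. 10 (2001).
12. E. Hurley, R. de Joannis de Verclos, R. J. Kang, *An improved procedure for colouring graphs of bounded local density*, arXiv:2007.07874.
13. J. Kahn, *Asymptotically good list-colorings*, J. Combin. Theory Ser. A 73 (1996).
14. T. Kelly, D. Kühn, D. Osthus, *A special case of Vu's conjecture: coloring nearly disjoint graphs of bounded maximum degree*, arXiv:2109.11438.
15. H. A. Kierstead, A. V. Kostochka, *A short proof of the Hajnal–Szemerédi theorem on equitable colouring*, Combin. Probab. Comput. 17 (2008).
16. M. Molloy, B. Reed, *Graph Colouring and the Probabilistic Method*, Springer, 2002.
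17. R. O'Donnell, M. Saks, O. Schramm, R. Servedio, *Every decision tree has an influential variable*, FOCS 2005.
18. C. Qiao, Z. Lu, H. Song, *The proof of the Alon–Kim conjecture*, arXiv:2611.13698.
19. B. Reed, *$\omega$, $\Delta$, and $\chi$*, J. Graph Theory 27 (1998).
20. V. H. Vu, *A general upper bound on the list chromatic number of locally sparse graphs*, Combin. Probab. Comput. 11 (2002).
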